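\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\SL}{SL}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}
\def\LL{\mathbb L}\def\oh{\mathcal O}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cK{\mathcal K}\def\cF{\mathcal F}\def\bD{\mathbf D}
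\def\sK{\mathsf K}\def\lra{\longrightarrow}

\begin{document}

\title[Heegner cycles modulo prime powers]{Heegner cycles in Griffiths groups of Kuga--Sato varieties modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The purpose of this article is to prove that, for every prime $p$, there is an integer $m$ such that each class in the Chow group modulo $p^m$ of a complex Kuga--Sato variety contains only finitely many complex multiplication cycles. The imaginary quadratic field and the conductor both vary freely, and no Heegner hypothesis is imposed. If the field is fixed, then $m=1$ works for all but finitely many $p$. It is also shown that any infinite set of these cycles has $p$-adic Abel--Jacobi images spanning an infinite dimensional space, in every cuspidal component. These results strengthen a theorem of David Lilienfeldt, according to which the Heegner cycles of a fixed field generate a subgroup of infinite rank in the Griffiths group.
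\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Heegner cycles}

The fibres of an odd dimensional Kuga--Sato variety above points with complex multiplication (CM) carry distinguished null-homologous cycles. They are called CM cycles, or Heegner cycles in the presence of the Heegner hypothesis. Schoen \cite{Sch86} used them to show that the Griffiths group of a Kuga--Sato threefold over $\bar\Q$ has infinite rank, and Besser \cite{Bes} treated the analogous varieties over Shimura curves. Lilienfeldt \cite[Theorem 1.4]{Lil}, building on \cite{BDLP}, proved in every odd dimension at least $3$ that the Heegner cycles of one imaginary quadratic field already generate a subgroup of infinite rank. Burungale \cite{Bur} had obtained results of this kind by Iwasawa theory.

\subsection{The Griffiths group modulo a prime}

A rank statement does not exclude that the cycles become divisible over an algebraically closed field, as Heegner points do. Bloch and Esnault \cite{BE} found a criterion for non-divisibility by a prime $p$ of good ordinary reduction. Schoen \cite{Sch02} applied it to a specially constructed sequence of CM cycles on a fibre product of elliptic surfaces, and deduced that the cube of the Fermat cubic has infinite Chow group modulo every $p\equiv1\pmod 3$. Scavia \cite{Sca} extended this to all $p>5$ using the work of Farb, Kisin, and Wolfson \cite{FKW}. Totaro \cite{Tot} treated all primes for very general abelian threefolds by working modulo a large power of $p$.

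The present article shows that, on a Kuga--Sato variety, neither the prime nor the sequence of CM points needs to be chosen.

\subsection{Main results}

\subsubsection{Setup and assumptions}\label{ss:setup}

Let $N\geq5$ and $k=2r\geq2$. Write $E\to Y:=Y_1(N)$ for the universal elliptic curve over $\Q$, and $W$ for the Kuga--Sato compactification of its $k$-fold fibre product. The group $\Lambda=(\Z/N\Z\rtimes\mu_2)^k\rtimes S_k$ acts on $W$. Scholl's projector $\epsilon$ \cite{Scholl,BDP} is attached to the character of $\Lambda$ which is trivial on translations and is the sign on each $\mu_2$ and on $S_k$.

Let $x\in Y(\bar\Q)$ be any CM point. The action on the Lie algebra identifies $\End(E_x)$ with an order, of discriminant $D_x$, in a field $K_x\subset\bar\Q$. If $\Gamma_x\subset E_x^2$ is the graph of $\sqrt{D_x}$, then the CM cycle of $x$ is
\[
\Delta_x:=|\Lambda|\,\epsilon\,(\Gamma_x^r)\in\CH^{r+1}(W_{\bar\Q})_0.
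\]
The cycle $\tilde\Delta^{\mathrm{HC}}_\varphi$ of \cite{Lil} is of this form whenever the degree of the isogeny $\varphi$ equals the conductor of its target.

\subsubsection{CM cycles modulo prime powers}

\begin{theorem}\label{A}
With the assumptions of Section \ref{ss:setup}, let $p$ be any prime. There is an integer $m=m(N,k,p)$ such that the map
\[
\{\text{CM points of }Y\}\lra\CH^{r+1}(W_\C)/p^m,\qquad x\mapsto\Delta_x,
\]
has finite fibres. In particular, every infinite set of CM points has infinite image in $\Gr^{r+1}(W_\C)/p^m$.
\end{theorem}

It follows that $\Gr^{r+1}(W_\C)/p$ is infinite for all $p$, including $2$ and the divisors of $N$. One cannot always take $m=1$, since each $\Delta_x$ is divisible by $2$. For a fixed field, which is the setting of \cite{Lil}, this optimal exponent is valid for almost all primes:

\begin{theorem}\label{B}
There is a constant $p_0=p_0(N,k)$ such that, for every prime $p>p_0$ and every imaginary quadratic field $K$, the map $x\mapsto\Delta_x$ from the CM points with $K_x=K$ to $\CH^{r+1}(W_\C)/p$ has finite fibres.
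\end{theorem}

\begin{remark}
The proof gives no explicit value for $m$. We do not prove that $m=1$ works for large $p$ when the field varies as well.
\end{remark}

\subsubsection{\'Etale Abel--Jacobi images}

By a \emph{cuspidal component} we mean an irreducible quotient $V$ of the $\Q_p[G_\Q]$-module $\epsilon H^{k+1}(W,\Q_p(r+1))$. Cuspidal components exist because $S_{k+2}(\Gamma_1(N))\neq0$. Each gives an Abel--Jacobi map
\[
\AJ_V:\CH^{r+1}(W_{\bar\Q})_0\lra J(V):=\varinjlim_{[F:\Q]<\infty}H^1(F,V).
\]

\begin{theorem}\label{C}
Let $p$ be any prime and $V$ any cuspidal component. A finite dimensional subspace of $J(V)$ contains $\AJ_V(\Delta_x)$ for only finitely many CM points $x$. Consequently, the cycles attached to any infinite set of CM points generate a subgroup of infinite rank in $\Gr^{r+1}(W_{\bar\Q})$.
\end{theorem}

\begin{remark}
Theorem \ref{C} contains \cite[Theorem 1.4]{Lil}. It also shows that $\AJ_V(\Delta_x)\neq0$ with finitely many exceptions. Non-vanishing of this type is obtained in \cite[Remark 1.6]{Lil} conditionally on the injectivity of the \'etale Abel--Jacobi map. For Heegner points in finite rank subgroups of elliptic curves, the analogous finiteness is due to Buium and Poonen \cite{BP}.
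\end{remark}

\subsection{Strategy}

Following Bloch and Esnault, we reduce non-divisibility over $\C$ to a bound on coniveau and a statement about Galois cohomology. The bound on coniveau is deduced here from the Hodge--Tate map, which is available at every prime. It remains to show that Galois conjugation moves the Abel--Jacobi class of $\Delta_x$ modulo a fixed power of $p$. We do this locally at $p$. An infinite sequence of CM points has a subsequence which either tends to the Gauss point of the $j$-line or stays in a compact part of the supersingular locus (compare \cite{HMR}). In the first case, the local Galois groups of the CM points see a large part of the inertia group at the Gauss point, which acts non-trivially by Hodge--Tate theory. In the second case, equidistribution reduces the problem to a differential equation.

Theorem \ref{B} uses instead the combination of supersingular reduction and Ihara's theorem found in the work of Cornut \cite{Cor}, which builds on that of Vatsal \cite{Vat} and was adapted to higher weight by Howard \cite{How}.

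\subsection{Outline}

Section \ref{s:aj} expresses the Abel--Jacobi classes in terms of one local system on $Y$. Section \ref{s:ht} relates them to divisibility. Sections \ref{s:inertia} and \ref{s:formal} concern the Gauss point, and Section \ref{s:ss} the supersingular locus. The local results are combined in Section \ref{s:global}, and the three theorems are proved in Section \ref{s:end}.

\subsection{Notations and conventions}

Embeddings of $\bar\Q$ into $\C$ and $\bar\Q_p$ are fixed, and $\sqrt{D_x}$ has positive imaginary part. We write $C$ for the completion of $\bar\Q_p$, $v$ for its valuation with $v(p)=1$, and $G_F$ for the absolute Galois group of a field $F$. Cohomology of varieties over number fields is geometric \'etale cohomology. The subscript $0$ denotes cycles with trivial rational cohomology class, and $\Gr$ is their group modulo algebraic equivalence. Algebraically trivial cycles over $\C$ form a divisible group, so $\CH_0\to\CH/p^m$ factors through $\Gr/p^m$. Finally, $F_x:=K_x(x)$. This is an abelian extension of $K_x$, and $\sigma\Delta_x=\Delta_{\sigma x}$ for $\sigma\in G_{K_x}$.

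\section{Abel--Jacobi images of cycles in CM fibres}\label{s:aj}

\subsection{An extension of local systems}

Let $\cH:=\Hom(T_pE,\Z_p)$, $\cL:=(\Sym^k\cH)(r)$, and $H:=H^1(Y,\cL(1))$. The zero section makes $\cH^{\otimes k}[-k]$ a direct summand of the derived direct image of $\Z_p$ under $E^k\to Y$, and the inclusion commutes with pull-back by isogenies. We obtain a map $H^{k+1}(W,\Z_p(r+1))\to H$. After inverting $p$, it identifies the image of $\epsilon$ with the parabolic part of $H$, which is a direct summand cut out by Hecke operators \cite{Scholl}.

Over $\bar\Q_p$, a cuspidal component $V$ is a sum of twists of the irreducible representations attached to newforms of weight $k+2$. It therefore has the following properties \cite{Scholl,Sai}:
\begin{itemize}
\item[(V1)] $V$ is pure of weight $-1$.
\item[(V2)] $V$ is de Rham at $p$, and its Hodge filtration jumps exactly at $-r-1$ and $r$.
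\item[(V3)] Over any finite extension of $\Q_p$ we have $\bD_{\rm st}(V)^{\varphi=1,\mathsf N=0}=0$, since the kernel of the monodromy operator $\mathsf N$ has negative weights.
\end{itemize}
Until Section \ref{s:end}, we fix $V$, a stable lattice $T\subset V$, and a non-zero $G_\Q$-equivariant map $\varpi:H\to T$. We do not assume that $\varpi$ is surjective.

Since $Y$ is affine, each point $y$ gives an exact sequence $0\to H\to H^1(Y-\{y\},\cL(1))\to\cL_y\to0$. These are the stalks of a sequence of lisse sheaves on $Y$. Pushing it out by $\varpi$ gives
\begin{equation}\label{ext}
0\lra T\lra\cM\lra\cL\lra0.
\end{equation}
For $\lambda\in T^\vee$, let $\xi_\lambda\in H^1(Y,\cL^\vee)$ be the class of the push-out of \eqref{ext} by $\lambda$. Up to sign, it is the image of $\lambda\circ\varpi\in H^\vee=H^1_c(Y,\cL^\vee)$. Indeed, the fibre of $H^1_c(Y-\{y\},\cL^\vee)\to H^1_c(Y,\cL^\vee)$ above the class of a torsor is the stalk of that torsor at $y$.

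The Weil pairing embeds $\cL^\vee$ in $\cH^{\otimes k}(r)$. Thus $\lambda\circ\varpi$ defines a compactly supported class on $E^k$, and hence a class $\tilde\xi_\lambda\in H^{k+1}(W,\Z_p(r))$ whose restriction to $E^k$ is the image of $\xi_\lambda$. As $V$ is cuspidal, $\lambda\mapsto\tilde\xi_\lambda$ embeds $V^\vee(-r)$ in $H^{k+1}(W,\Q_p)$.

\subsection{The classes of CM cycles}

For a CM point $x$, let $\theta=(D_x+\sqrt{D_x})/2$ and consider the quadratic form $Q_x(u):=\langle u,\theta u\rangle$ on $T_pE_x$, with values in $\Z_p(1)$. It is non-zero modulo $p$ because $\theta$ is not a scalar modulo $p$. Hence $Q_x^r$ is a $G_{F_x}$-invariant element of $\cL_x-p\cL_x$.

\begin{definition}
Let $\kappa(x)\in H^1(F_x,T)$ be the image of $Q_x^r$ under the connecting map of \eqref{ext}, and let $\kappa_n(x)\in H^1(F_x,T/p^n)$ be its reduction.
\end{definition}

The class of $\Gamma_x$ projects to $\pm2Q_x$ in $(\Sym^2\cH_x)(1)$. The class of $\Delta_x$ in its fibre thus projects to $c_kQ_x^r$, where $c_k=\pm2^r|\Lambda|$ is independent of $x$. By the description of the Abel--Jacobi map through Gysin sequences \cite[\S9]{Jan}, for a suitable $\varpi$ the class $\AJ_V(\Delta_x)$ is a fixed non-zero multiple of $\kappa(x)$.

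\section{The Hodge--Tate map and divisibility}\label{s:ht}

\subsection{Gauss valuations}

Let $d=k+1$. For a smooth rigid space $S$ over $C$ there is a map from the pro-\'etale cohomology group $H^d(S,\hat\oh)$ to $H^0(S,\Omega^d)(-d)$, compatible with \'etale pull-back. It gives the Hodge--Tate map
\[
\HT:H^d(W,\Q_p)\otimes C\lra H^0(W_C,\Omega^d)(-d).
\]
This map is $G_{\Q_p}$-equivariant, and its kernel is an iterated extension of modules $C(-i)$ with $i<d$ \cite[\S3]{Sur}. By (V2), we deduce:
\begin{equation}\label{nonzero}
\parbox{0.82\textwidth}{$\HT$ is non-zero on every $G_\Q$-stable subspace of $H^d(W,\Q_p)$ which admits $V(-r-1)$ or $V^\vee(-r)$ as a quotient.}
\end{equation}

A \emph{Gauss valuation} on a function field over $\bar\Q_p$ is a real valuation extending $v$ whose residue field has the same transcendence degree over $\bar\F_p$. Its value group is $\Q$, and finite extensions have no defect by the stability theorem \cite{Kuh}. A finite extension is therefore unramified as soon as its residue extension is separable.

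\begin{lemma}\label{lem:ht}
Let $\cF$ be the strict henselisation of $\bar\Q_p(W)$ at a Gauss valuation. If $\xi\in H^d(W,\Z_p)$ vanishes in $H^d(\cF,\Z/p^m)$ for all $m$, then $\HT(\xi)=0$.
\end{lemma}

\begin{proof}
Lift a separating transcendence basis of the residue field to $t_1,\dots,t_d\in\bar\Q_p(W)$. Then $\cF$ is the strict henselisation of $\bar\Q_p(t_1,\dots,t_d)$. It is thus a filtered colimit of rings $R[1/p]$, where $R$ is \'etale over $\bar\Z_p[t_1^{\pm1},\dots,t_d^{\pm1}]$ with integral special fibre and $\operatorname{Spec}R[1/p]$ is \'etale over $W_{\bar\Q_p}$. The transition maps between the completions $\hat R[1/p]$ are isometric. Trivialise the Tate twist and write $\HT(\xi)=\phi\,\omega$, with $\omega=\bigwedge dt_i/t_i$.

Let $S$ be the affinoid attached to $\hat R[1/p]$. By the almost purity computation of \cite[\S5]{Scholze} (see also \cite[\S8]{BMS}), the image of $H^d(S,\hat\oh^+)$ in $\Omega^d(S)$ lies in $p^{-c}\hat R\omega$, where $c$ depends only on $d$. Given $m$, choose $R$ such that $\xi$ vanishes modulo $p^m$ on $R[1/p]$. Its image in $H^d(S,\hat\oh^+)$ is then divisible by $p^m$, so $|\phi|\leq|p|^{m-c}$. As $m$ is arbitrary, $\phi=0$.
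\end{proof}

\subsection{Divisible cycles}

\begin{proposition}\label{prop:div}
For every $n$ there is an $m$ with the following property. If $x$ is a CM point, $\sigma\in G_{K_x}$, and $\Delta_{\sigma x}-\Delta_x\in p^m\CH^{r+1}(W_\C)$, then $c_k\kappa_n(\sigma x)=c_k\kappa_n(x)$.
\end{proposition}

\begin{proof}
Let $\mathcal N_m\subset H^d(W,\Z/p^m(r+1))$ consist of the classes which vanish on some dense open subset. By Lemma \ref{lem:ht}, the $G_\Q$-module $\varprojlim\mathcal N_m$ is killed by $\HT$. It therefore maps to zero in $T$, by \eqref{nonzero} and the irreducibility of $V$. The groups $\mathcal N_m$ are finite, so we may choose $m\geq n$ such that $\mathcal N_m$ maps to zero in $T/p^n$.

Let $Z=\Delta_{\sigma x}-\Delta_x$, and let $S$ be the union of the fibres above $x$ and $\sigma x$. By specialisation, $Z$ is divisible by $p^m$ over $\bar\Q$. The rational equivalence expressing this involves subvarieties of dimension $r+1<\dim W$. Hence there is a proper closed subset $S'\supset S$, defined over $F_x$, in whose Chow group $Z$ is divisible by $p^m$. With coefficients in $\Z/p^m(r+1)$, consider the exact sequence
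\[
H^d_{S'}(W)\lra H^d_{S'-S}(W-S)\lra H^{d+1}_S(W)\lra H^{d+1}_{S'}(W).
\]
The class of $Z$ in the third group comes from an element $w$ of the second. For $\tau\in G_{F_x}$, the difference $\tau w-w$ comes from the first group, whose image in $H^d(W)$ lies in $\mathcal N_m$.

The image of $w$ in $H^1(Y-\{x,\sigma x\},\cL(1)/p^m)$ has residues $c_kQ_{\sigma x}^r$ and $-c_kQ_x^r$. Thus $c_k(\kappa_n(\sigma x)-\kappa_n(x))$ is represented by the image in $T/p^n$ of the cocycle $\tau\mapsto\tau w-w$, which is zero.
\end{proof}

\section{Inertia at the Gauss point}\label{s:inertia}

Let $\cK=\bar\Q_p(Y)$, and let $\eta$ be an extension to $\bar\cK$ of the standard Gauss valuation of $\bar\Q_p(j)$. Let $I\subset\mathcal D\subset G_\cK$ be its inertia and decomposition groups. In this section, Tate twists are trivialised and local systems are viewed as $G_\cK$-modules.

The curve $E_\cK$ is a quadratic twist of a curve with good ordinary reduction at $\eta$. Each $\gamma\in I$ therefore acts on its torsion as plus or minus a unipotent element. In the minus case the fixed points of $\gamma$ are killed by $4$, which is impossible as $N\geq5$. So $E$ has good ordinary reduction over $\bar\cK^I$. If $e\in T_pE$ generates the Tate module of the formal group, we may write
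\[
\delta e=\chi(\delta)e\quad(\delta\in\mathcal D),\qquad \gamma u=u+t(\gamma)\langle e,u\rangle e\quad(\gamma\in I).
\]
The character $\chi$ has infinite order by Igusa's theorem \cite[Chapter 12]{KM}. The homomorphism $t$ is non-zero, because the $j$-invariants of the quotients of $E$ by subgroups of $p$-power order include lifts of $\bar j^{1/p^a}$ for every $a$.

Let $I_0:=\ker t$. For $\gamma\in I_0$, the endomorphism $\gamma-1$ of $\cM$ induces a map $\xi(\gamma):\cL\to T$.

\begin{proposition}\label{prop:inertia}
There is an integer $n_1$, independent of $\eta$, such that for every $l\in\cL-p\cL$ some $\gamma\in I_0$ satisfies $\xi(\gamma)l\notin p^{n_1}T$.
\end{proposition}

\begin{proof}
There are finitely many $\eta$ up to $G_\cK$-conjugacy, and $\cL-p\cL$ is compact. It suffices to show that $\bigcap_{\gamma\in I_0}\ker\xi(\gamma)=0$. This submodule is saturated and $I$-stable. If it is non-zero, it contains the line of $I$-invariants, which is generated by $b^k$ with $b=\langle e,\cdot\rangle$.

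Assume this, and lift $b^k$ to $w\in\cM$. The homomorphism $\beta:I\to T$ given by $\beta(\gamma)=\gamma w-w$ vanishes on $I_0$, so it is $t$ times a vector of $V$. For $\delta\in\mathcal D$ we have
\[
\beta(\delta\gamma\delta^{-1})=\chi(\delta)^{-k}\beta(\gamma),\qquad t(\delta\gamma\delta^{-1})=\chi(\delta)^2t(\gamma).
\]
Since $\chi^{k+2}\neq1$, we get $\beta=0$. Consequently, the image of each $\xi_\lambda$ in $H^1(I,\cH^{\otimes k})$ comes from $H^1(I,\mathcal A)$, where $\mathcal A\subset\cH^{\otimes k}$ is the kernel of evaluation at $e^{\otimes k}$.

Fix $m$. Let $\psi:E'\to E$ be the isogeny over $\bar\cK^I$ dual to the quotient by the subgroup generated by $e$ modulo $p^m$. It is \'etale over the valuation ring, and $\psi(T_pE')=\Z_pe+p^mT_pE$. Pull-back by $\psi^k$ therefore kills $\mathcal A$ modulo $p^m$, so it kills $\tilde\xi_\lambda$ modulo $p^m$. The generic point of the special fibre of $E^k$ defines a Gauss valuation on $\bar\Q_p(W)$, and the function field of $(E')^k$ is contained in its strict henselisation. Lemma \ref{lem:ht} gives $\HT(\tilde\xi_\lambda)=0$ for all $\lambda$, contradicting \eqref{nonzero}.
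\end{proof}

\section{Formal CM points near the Gauss point}\label{s:formal}

\subsection{Quasi-canonical liftings}

Let $\sK$ be either $\Q_p\times\Q_p$ or a quadratic extension of $\Q_p$ in $\bar\Q_p$. Put $L_0=\Q_p$ in the split case and $L_0=\sK$ otherwise, and let $\LL=L_0^{\rm ab}$. Let
\[
\rho:\Gal(\LL/L_0^{\rm ur})\simeq\oh_{L_0}^\times\subset\oh_\sK^\times
\]
be the Lubin--Tate character, the inclusion being $u\mapsto(u,1)$ in the split case. For $\nu\geq0$, let $\oh_\nu=\Z_p+p^\nu\oh_\sK$ and let $M_\nu$ be the fixed field of $\rho^{-1}(\oh_\nu^\times)$.

Denote by $\Sigma_\nu$ the set of $y\in Y(\bar\Q_p)$ such that $E_y$ has good reduction and $\End(E_y[p^\infty])\simeq\oh_\nu$ over $\bar\Z_p$. We normalise the isomorphism by the action on the Lie algebra. The following facts come from Serre--Tate theory in the split case, where the reduction is ordinary, and from \cite{Gro} in the non-split case, where it is supersingular:
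\begin{itemize}
\item[(Q1)] $E_y$ has a model with good reduction over $M_\nu$, on whose $p$-adic Tate module Galois acts by $\rho$. In particular $\Sigma_\nu\subset Y(\LL)$.
\item[(Q2)] For $\nu\geq1$, the parameter of this model in the universal deformation space of its reduction is a uniformiser of $M_\nu$, up to completion.
\item[(Q3)] In the split case, only finitely many points of $\Sigma_\nu$ have a given reduction.
\end{itemize}
Fix a generator $\theta$ of the $\Z_p$-algebra $\oh_\nu$. The construction of Section \ref{s:aj} defines $Q_y$ and classes $\kappa(y)\in H^1(\LL,T)$ and $\kappa_n(y)\in H^1(\LL,T/p^n)$, equivariantly for $G_{L_0}$. When $y$ is a CM point $x$, these are the restrictions of the global classes, up to a unit in $\Z_p$ which depends only on $D_x$.

\subsection{Specialisation of inertia}

In the rest of this section, $y_i\in\Sigma_{\nu_i}$ are distinct points such that
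\[
\text{(a) }\nu_i\to\infty,\qquad\text{or}\qquad\text{(b) }\sK\text{ is split and }\nu_i=\nu\text{ is constant}.
\]
Write $j(y_i)=J_i(u_i)$, where $u_i$ is the deformation parameter and $J_i$ is a power series over the Witt vectors of $\bar\F_p$. The derivative $J_i'$ is non-zero modulo $p$, and it is a unit unless the reduction has $j$-invariant $0$ or $1728$. By (Q2) and (Q3), we have $v(j(y_i)-a)\to0$ for each $a\in\bar\Z_p$.

Extend each $y_i$ to a $\bar\Q_p$-point $z_i$ of the normalisation of $Y_{\bar\Q_p}$ in $\bar\cK$. Any $h\in\bar\cK$ can be evaluated at all but finitely many $z_i$. Fix a non-principal ultrafilter on the indices, to which limits and the words ``almost all'' will refer. Then $\eta(h):=\lim v(h(z_i))$ extends the Gauss valuation of $\bar\Q_p(j)$. Let $I_0$ be the corresponding group of Section \ref{s:inertia}.

\begin{lemma}\label{lem:spec}
For a finite extension $L$ of $L_0$, let $\cF_L$ be the field of all $h\in\bar\cK$ such that $h(z_i)\in LM_{\nu_i}$ for almost all $i$. Then $I_0$ fixes $\cF_L$ pointwise.
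\end{lemma}

\begin{proof}
\emph{Case (a).} For $\omega\in\Omega_{\bar\Z_p/\Z_p}$, let $\delta(\omega)$ be the valuation of its annihilator. We have $\delta(a\omega)=\max(0,\delta(\omega)-v(a))$. If $M/\Q_p^{\rm ur}$ is finite with different $\mathfrak d_M$, then $\delta(da)\leq v(\mathfrak d_M)$ for $a\in\oh_M$, with equality for a uniformiser \cite{Fon}. From some point on, the $M_\nu$ are the layers of a totally ramified $\Z_p$-extension. Hence $v(\mathfrak d_{M_\nu})\to\infty$ and $v(\mathfrak d_{LM_\nu})-v(\mathfrak d_{M_\nu})\to0$ \cite[\S3]{Tat}. Since $v(J_i'(u_i))\to0$, (Q2) gives
\begin{equation}\label{diff}
\delta(d(j(y_i)))=v(\mathfrak d_{LM_{\nu_i}})+o(1)\lra\infty.
\end{equation}

Let $h\in\cF_L$ satisfy $\eta(h)>0$ and $h':=dh/dj\neq0$. Let $P(j,h)=0$ be an irreducible relation with coefficients in $\Z_p$. In $\Omega_{\bar\Z_p/\Z_p}$ we have
\[
P_1(z_i)\,d(j(y_i))+P_2(z_i)\,d(h(z_i))=0,
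\]
where $P_1,P_2\in\bar\cK^\times$ are the partial derivatives of $P$ at $(j,h)$. The valuations of the two coefficients have finite limits, and $h'=-P_1/P_2$. By \eqref{diff}, the first term is non-zero for almost all $i$, and
\[
v(h'(z_i))=\delta(d(j(y_i)))-\delta(d(h(z_i)))\geq o(1).
\]
Thus $\eta(h')\geq0$. Scaling by constants, we obtain $\eta(h')\geq\eta(h)$ on the field $\bigcup_L\cF_L$, which contains $\bar\Q_p(j)$. On the residue field of any finite subextension, $d/dj$ therefore induces a derivation sending $\bar j$ to $1$. So $\bar j$ is not a $p$-th power there, and this residue field is separable over $\bar\F_p(\bar j)$. By the stability theorem, $\bigcup_L\cF_L$ is unramified over $\bar\Q_p(j)$ at $\eta$, and is fixed by $I$.

\emph{Case (b).} Here $\eta$ is discrete on $\cF_L$, with the same value group as $LM_\nu$. Let $C_{i,a}\subset E_{y_i}[p^a]$ be generated by a primitive vector of $T_pE_{y_i}$ on which $\sK$ acts by its second projection. For almost all $i$ it is the specialisation of one subgroup $C_a\subset E_{\bar\cK}$. The function $j_a:=j(E/C_a)$ is fixed by $I_0$, and lies in $\cF_L$ by (Q1).

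For $a\geq\nu$, the isogeny $E_{y_i}/C_{i,a}\to E_{y_i}/C_{i,a+1}$ is \'etale. Hence $\bar j_{a+1}^{\,p}=\bar j_a$ in the residue field of $\eta$. Moreover $\bar j$ is algebraic over $\bar\F_p(\bar j_\nu)$ by the modular equation. The field $\cF_0=LM_\nu(j,j_\nu,j_{\nu+1},\dots)$ thus has perfect residue field. The extension $\cF_L/\cF_0$ of discretely valued fields has ramification index $1$, so it is unramified. As $I_0$ fixes $\cF_0$, it fixes $\cF_L$.
\end{proof}

\begin{proposition}\label{prop:gauss}
Let $n\geq n_1$ and let $L/L_0$ be finite. In cases (a) and (b), the classes $\kappa_n(y_i)$ cannot all be fixed by $G_L$.
\end{proposition}

\begin{proof}
Suppose that they are. The group $H^1(\LL,T/p^n)^{G_L}$ is finite by inflation--restriction, since $G_{L\cap\LL}$ and $\Gal(\LL/L\cap\LL)$ have finite cohomology with finite coefficients. After enlarging $L$, we may assume that all $\kappa_n(y_i)$ vanish over $L\LL$, that $G_L$ acts trivially on $T/p^n$, and that $\rho$ maps the inertia group $I_L$ into $1+p^2\oh_{L_0}$. Let $p^a$ be the index of $\rho(I_L)$ in this group, and put $m=n+a+2+v(N)$. Discard the points with $j=0$ or $1728$.

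Let $G_i$ be the stabiliser of $y_i$ in $G_{LM_{\nu_i}}$. We claim that
\begin{equation}\label{claim}
\parbox{0.82\textwidth}{any $\sigma\in G_i$ acting trivially on $E_{y_i}[p^m]$ fixes the lifts of $Q_{y_i}^r$ to $\cM_{y_i}/p^n$.}
\end{equation}
Indeed, $G_i$ acts on these lifts through a homomorphism $G_i\to T/p^n$, which factors through $\rho(G_i)$ by our choice of $L$. By (Q1), $\rho(G_i)$ contains $\rho(I_L)\cap(1+Np^2\oh_{\nu_i})$, and $\sigma$ acts on $T_pE_{y_i}$ by $\pm\rho(\sigma)$. The sign is positive because $\rho(\sigma)\equiv1\pmod{p^2}$. So $\rho(\sigma)\in1+p^m\oh_{\nu_i}$. Taking logarithms, we find $\rho(\sigma)=g^{p^{n+a}}$ with $g\in\oh_{L_0}^\times\cap(1+Np^2\oh_{\nu_i})$. Then $g^{p^a}\in\rho(G_i)$, so $\rho(\sigma)$ is a $p^n$-th power in $\rho(G_i)$. This proves \eqref{claim}.

Choose a finite Galois extension $\mathcal Z\subset\bar\cK$ of $L(j)$ which contains $L(Y)$ and trivialises $E[p^m]$ and $\cM/p^n$. For almost all $i$, the point $z_i$ defines a homomorphism $G_{LM_{\nu_i}}\to\Gal(\mathcal Z/L(j))$ whose image $G$ is independent of $i$. We have $\mathcal Z^G\subset\cF_L$, so the image of $I_0$ lies in $G$ by Lemma \ref{lem:spec}. Each $\gamma\in I_0$ fixes $L(Y)$ and $E[p^m]$, and thus acts on $\mathcal Z$ as some $\sigma$ in \eqref{claim}. Hence $\xi(\gamma)Q_{y_i}^r\equiv0\pmod{p^n}$ for all $\gamma\in I_0$, contradicting Proposition \ref{prop:inertia}.
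\end{proof}

\section{Supersingular orbits}\label{s:ss}

In this section $\sK$ is a field. Let $B$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$, and use a superscript $1$ for elements of reduced norm $1$. The group $\oh_{B_p}^\times$ acts continuously on the deformations, with level structure, of a supersingular elliptic curve \cite{RZ}. By an \emph{orbit} we mean the image in $\Sigma_\nu$ of an orbit of $B_p^1$.

All points of $\Sigma_\nu$ have isomorphic $p$-divisible groups over $\bar\Z_p$, and they are defined over one finite extension of $\sK$. The corresponding deformations of a given curve are permuted transitively by $\oh_{B_p}^\times$, and the centre acts trivially on them. Since $[\oh_{B_p}^\times:\Z_p^\times B_p^1]\leq4$ and there are at most $N^2$ level structures, the number of orbits in $\Sigma_\nu$ is bounded independently of $\nu$. The group $G_\sK$ permutes these orbits.

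\begin{proposition}\label{prop:ss}
The map $y\mapsto\kappa(y)\in H^1(\LL,T)$ is not constant on any orbit.
\end{proposition}

\begin{proof}
Suppose that it is constant on the orbit of $y$, and let $L\supset\sK$ be a finite extension over which $\Sigma_\nu$ is defined. The abelian group $\Gal(L\LL/L)$ has no invariants in $V^{G_{L\LL}}$ by (V3), and hence no cohomology. So the classes are already constant in $H^1(L,V)$.

\emph{Step 1: a locally constant $(\varphi,\mathsf N)$-module.} The stalks of $\cH$ and $\cM$ at classical points are, after inverting $p$, subquotients of the cohomology of smooth varieties. They are de Rham \cite{Kis}, so these are de Rham local systems \cite{LZ}. Shimizu's theorem \cite[\S\S7--9]{Shi} states that a de Rham local system becomes horizontal semistable on a neighbourhood of a given classical point, after a finite extension of the base field. Thus, after enlarging $L$, there is a disc $S$ around $y$ and an exact sequence of $(\varphi,\mathsf N)$-modules
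\[
0\lra\bD(V)\lra\bD(\cM)\lra\bD(\cL)\lra0
\]
with two properties. Its tensor product with $L$ consists of the horizontal sections of the de Rham bundles of \eqref{ext} on $S$. At each point of $S(L)$, it specialises to $\bD_{\rm st}$ of the stalk of \eqref{ext}.

By (V3), the linear span of $\bD(\cM)^{\varphi=1,\mathsf N=0}$ injects into $\bD(\cL)$. Choose a linear section $s:\bD(\cL)\to\bD(\cM)$ whose image contains this span, and extend it horizontally. The filtration of $\cL_{\rm dR}$ has jumps $-r,\dots,r$. By (V2), there is a unique $\oh_S$-linear map
\[
\Phi:\cL_{\rm dR}\lra(V_{\rm dR}/\Fil^0)\otimes\oh_S
\]
such that $s(l)-\Phi(l)\in\Fil^a\cM_{\rm dR}$ whenever $l\in\Fil^a\cL_{\rm dR}$ and $|a|\leq r$. It plays the role of the Coleman primitive of \cite{BDP}. Griffiths transversality gives
\begin{equation}\label{griff}
d(\Phi(l))=\Phi(\nabla l)\qquad\text{for }l\in\Fil^{1-r}\cL_{\rm dR}.
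\end{equation}

\emph{Step 2: $\Phi_{y'}(Q_{y'}^r)$ is constant for $y'\in S(L)$ in the orbit.} The extensions of $\Q_p$ by $V$ defined by $\kappa(y)$ and $\kappa(y')$ are isomorphic. Let $w\in\bD(\cM)$ be the image of $s(Q_y^r)$ under the induced isomorphism. This isomorphism is the identity on $\bD(V)$, so $w-s(Q_y^r)$ is killed by $\varphi-1$ and $\mathsf N$. Hence $w$ lies in the image of $s$, and $w=s(Q_{y'}^r)$. The isomorphism also respects filtrations, which gives $\Phi_{y'}(Q_{y'}^r)=\Phi_y(Q_y^r)$.

\emph{Step 3: $\Phi=0$.} Let $P$ be the space of horizontal sections of $\cH_{\rm dR}$, that is, the crystalline cohomology of the reduction tensored with $L$. Choose a basis $e_1,e_2$ of $P$ such that $e_1$ spans the Hodge line at $y$ and $Q_y=e_1e_2$. By the Kodaira--Spencer isomorphism, we may shrink $S$ so that the Hodge line is spanned by $\omega=e_1+ze_2$ for a coordinate $z$ on $S$. The period map is equivariant for $B_p^\times$ \cite[Chapter 5]{RZ}. Thus, for $g\in B_p^1$ near $1$, the Hodge line and quadratic form of $gy$ are spanned by $ge_1$ and equal to $gQ_y$ respectively.

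The function $g\mapsto\Phi_{[ge_1]}((gQ_y)^r)$ is analytic near $1$ in $\SL(P)$, and constant near $1$ on $B_p^1$ by Step 2. The Lie algebra of $B_p^1$ spans that of $\SL(P)$ over $L$, so the function is constant. Taking $ge_1=\omega$ and $ge_2=e_2+t\omega$, we find that
\[
\Phi_z\bigl(\omega^r(e_2+t\omega)^r\bigr)
\]
is independent of $z$ and $t$. Since $r\geq1$, the coefficient of $t^r$ gives $\Phi(\omega^k)=0$. By \eqref{griff},
\[
\frac{d}{dz}\Phi(\omega^ie_2^{k-i})=i\,\Phi(\omega^{i-1}e_2^{k-i+1})\qquad(1\leq i\leq k),
\]
and descending induction yields $\Phi=0$.

\emph{Step 4: conclusion.} The section $s$ now splits $\cM_{\rm dR}$ as a filtered bundle with connection. The sheaf $\cM\otimes\hat\oh$ is recovered functorially from this bundle \cite[Theorem 7.6]{Scholze}, so \eqref{ext} splits on $S$ after tensoring with $\hat\oh$. Each $\xi_\lambda$ therefore vanishes in $H^1(S_C,\cL^\vee\otimes\hat\oh)$. The map from $\cL^\vee[-k]$ to the derived direct image of $\hat\oh_{E^k}(r)$ extends $\hat\oh_S$-linearly, so $\tilde\xi_\lambda$ vanishes in $H^{k+1}(E^k|_{S_C},\hat\oh(r))$. The form $\HT(\tilde\xi_\lambda)$ is then zero on a non-empty open subset of $W_C$, hence everywhere. This contradicts \eqref{nonzero}.
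\end{proof}

\begin{corollary}\label{cor:ss}
There is an $n\geq n_1$ such that $\kappa_n$ is non-constant on every orbit of every $\Sigma_\nu$.
\end{corollary}

\begin{proof}
The stabilisers of the orbits have bounded index in $G_\sK$, so they contain a common open subgroup $G_L$. If $\kappa_{n_1}$ is constant on an orbit, its value is fixed by $G_L$. By case (a) of Proposition \ref{prop:gauss}, this happens for only finitely many orbits. For these, apply Proposition \ref{prop:ss} and the equality $H^1(\LL,T)=\varprojlim H^1(\LL,T/p^n)$.
\end{proof}

\section{Galois orbits of CM points}\label{s:global}

\subsection{Equidistribution}

Let $B$ be any definite quaternion algebra over $\Q$, with maximal order $R$, and let $X=B^\times\backslash\hat B^\times$, where hats denote finite ad\`eles. Consider quadratic fields $K_i\subset B$ and elements $h_i\in\hat B^\times$ such that the discriminants of the orders $K_i\cap h_i\hat Rh_i^{-1}$ tend to $-\infty$. Let $\mu_i$ be the invariant probability measure on the image of $\hat K_i^\times h_i$ in $X$. The ad\`elic form of Duke's theorem \cite[Theorem 4.6]{ELMV} states that every weak limit of the $\mu_i$ is $\hat B^1$-invariant. (It is formulated modulo the centre, under which each $\mu_i$ is invariant.)

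\begin{lemma}\label{lem:equi}
Let $F/\Q$ be finite and Galois, and let $A_i\subset\hat K_i^\times$ be the subgroup corresponding to $FK_i\cap K_i^{\rm ab}$. There is an $h\in X$ such that, for every locally constant function $\phi$ on $X$, we have $\phi(h\hat B^1)\subset\phi(A_ih_i)$ for infinitely many $i$.
\end{lemma}

\begin{proof}
Let $\mu_i'\leq[F:\Q]\mu_i$ be the probability measure on $A_ih_i$. Pass to a subsequence with $\mu_i\to\mu$ and $\mu_i'\to\mu'$. It suffices to show that the support of $\mu'$ is $\hat B^1$-invariant.

Suppose that infinitely many $K_i$ do not embed in $F$. For these, $A_i$ is the inverse image under the norm of the open subgroup $A\subset\hat\Q^\times$ attached to $F\cap\Q^{\rm ab}$. Then $\mu_i'$ is the normalised restriction of $\mu_i$ to a fibre of the reduced norm $X\to\hat\Q^\times/A$. These finitely many fibres are open, closed, and $\hat B^1$-invariant, so $\mu'$ is invariant.

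Otherwise we may assume that all $K_i$ embed in $F$. Choose a prime $\ell$ which splits completely in $F$ and splits $B$. Then $K_{i,\ell}^\times\subset A_i$. Along a subsequence, the split subalgebras $h_{i,\ell}^{-1}K_{i,\ell}h_{i,\ell}$ of $M_2(\Q_\ell)$ converge to a subalgebra isomorphic to $\Q_\ell^2$ or $\Q_\ell[t]/(t^2)$. Its norm one group is non-compact and preserves $\mu'$. By the Howe--Moore theorem \cite{HM}, the bounded function $d\mu'/d\mu$ is invariant under $\SL_2(\Q_\ell)$. By strong approximation, a closed $\SL_2(\Q_\ell)$-invariant subset of $X$ is $\hat B^1$-invariant.
\end{proof}

\subsection{A finiteness result for Abel--Jacobi classes}

\begin{theorem}\label{thm:core}
There is an integer $n$, depending only on $\varpi:H\to T$, with the following property. For every number field $F$, only finitely many CM points $x$ satisfy $\kappa_n(\sigma x)=\kappa_n(x)$ for all $\sigma\in G_{FK_x}$.
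\end{theorem}

\begin{proof}
There are finitely many algebras $\sK$. Choose $n\geq n_1$ such that Corollary \ref{cor:ss} holds for all the non-split ones. Suppose that infinitely many points $x_i$ have the stated property. We may assume that $F$ is Galois and that $K_{x_i}\otimes\Q_p\simeq\sK$ is fixed. The local classes $\kappa_n(x_i)$ are then fixed by $G_{FL_0}$. By Proposition \ref{prop:gauss}, $\sK$ is a field, and we may assume that all $x_i$ lie in one $\Sigma_\nu$.

Let $B$ be as in Section \ref{s:ss}. The uniformisation of the supersingular locus \cite[Chapter 6]{RZ} covers $\Sigma_\nu$ by the images of finitely many continuous maps
\[
\Theta:X\lra\Sigma_\nu,\qquad h\mapsto[h_pz,h^p],
\]
where $z$ is a point of the Lubin--Tate space with level structure. We may assume that $x_i=\Theta(h_i)$ for one such map. Reduction of endomorphisms embeds $K_i=K_{x_i}$ in $B$. The order $K_i\cap h_i\hat Rh_i^{-1}$ agrees with $\End(E_{x_i})$ away from $p$, so its discriminant tends to $-\infty$.

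By the theory of complex multiplication, $\Theta(sh_i)$ is the conjugate of $x_i$ by the Artin symbol of $s\in\hat K_i^\times$, suitably normalised. (It is enough to check this when $s_p=1$, as such id\`eles are dense modulo $K_i^\times$.) Hence $\phi=\kappa_n\circ\Theta$ is constant on each $A_ih_i$.

The function $\phi$ is locally constant. Indeed, $(y,Q_y\bmod p^n)$ varies continuously with $h$ over a fixed finite extension of $\Q_p$, and near a rational point a finite \'etale cover is pulled back from that point. By Lemma \ref{lem:equi}, $\kappa_n$ is constant on some orbit $\Theta(hB_p^1)$. This contradicts the choice of $n$.
\end{proof}

\section{CM cycles in Griffiths groups}\label{s:end}

\subsection{Arbitrary primes}

\begin{proof}[Proof of Theorem \ref{A}]
Choose any $V$, $T$, and $\varpi$. Let $n$ be given by Theorem \ref{thm:core} for the map $c_k\varpi$, and let $m$ be given by Proposition \ref{prop:div} for $\varpi$ and $n$. Fix a CM point $x_0$, and suppose that $\Delta_x\equiv\Delta_{x_0}$ modulo $p^m$. This congruence holds over $\bar\Q$ by specialisation. Conjugating it gives $\Delta_{\sigma x}\equiv\Delta_x$ for all $\sigma\in G_{F_{x_0}K_x}$. Thus $c_k\kappa_n(\sigma x)=c_k\kappa_n(x)$ for these $\sigma$, which leaves finitely many possibilities for $x$.
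\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We first bound the torsion of $H^1(F_x,T)$. Let $\Gamma\subset G_\Q$ be the closed normal subgroup generated by the elements $(g^2cg^2c)^{(N^2)!}$, where $g\in G_\Q$ and $c$ is any complex conjugation. Ring class fields are generalised dihedral over $\Q$, and $F_x$ has degree at most $N^2$ over one. Hence $\Gamma\subset G_{F_x}$ for all $x$. By (V1), the determinant of $V$ is non-trivial on $\Gamma$, so $V^\Gamma=0$ by irreducibility. The group $(V/T)^\Gamma$ is therefore finite, and its order $a$ kills the torsion of every $H^1(F_x,T)$.

A finite dimensional subspace of $J(V)$ is fixed pointwise by some $G_F$. If it contains $\kappa(x)$, then $\kappa(\sigma x)-\kappa(x)$ is torsion for $\sigma\in G_{FK_x}$, so $a\kappa(\sigma x)=a\kappa(x)$. Theorem \ref{thm:core}, applied to $a\varpi$, proves the first assertion.

By (V2), there is no non-zero Galois map from the Tate module of a Jacobian to $V$ over any number field. Thus $\AJ_V$ vanishes on algebraically trivial cycles, and the second assertion follows.
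\end{proof}

\subsection{Large primes}

\begin{proof}[Proof of Theorem \ref{B}]
Farb, Kisin, and Wolfson \cite{FKW} (see also \cite[Theorem 2.1]{Sca}) prove the following. If a smooth proper variety has a non-zero holomorphic $i$-form and unramified good reduction at $p>i+2$, then some class in its $i$-th cohomology with $\F_p$-coefficients is non-zero at the generic point. So $\mathcal N_1\neq H^{k+1}(W,\F_p(r+1))$ for large $p$, in the notation of the proof of Proposition \ref{prop:div}.

On the other hand, $(1-\epsilon)H^{k+1}(W(\C),\Q)$ vanishes at the generic point. Indeed, the relative cohomology of $E^k\to Y$ is a sum of pieces $\Sym^a\cH(-b)[-a-2b]$. Those with $b>0$ are generated by multiples of divisor classes, and those with $b=0$ and $a<k$ do not contribute in degree $k+1$. For large $p$, it follows that
\[
\bar T:=\epsilon H^{k+1}(W,\F_p(r+1))/\epsilon\mathcal N_1\neq0.
\]
Also, for large $p$, the identifications of Section \ref{s:aj} hold integrally, and the parabolic part is a common direct summand of $H^1_c(Y,\cL(1))$ and $H$. Choose $p_0$ so that all this holds for $p>p_0$, and so that $p\nmid c_k$ and $p>k+3$. We obtain a surjection $\varpi:H\to\bar T$, and we use it to form \eqref{ext} modulo $p$ and the classes $\kappa_1(x)$. The extension is geometrically non-split. The second half of the proof of Proposition \ref{prop:div} applies with $m=n=1$. As in the proof of Theorem \ref{A}, an infinite fibre thus yields a Galois number field $F\supset K(\mu_{Np})$ and infinitely many points $x_i$, with field $K$, such that $\kappa_1$ is constant on each $G_Fx_i$.

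Let $\mathcal X$ be a geometric component of the complete modular curve of full level $Np$. It is defined over the field $F_1=K(\mu_{Np},\bar T)$. The sheaf $\cL/p$ is constant on it, so the extension gives a homomorphism
\[
\xi:\pi_1(\mathcal X_{F_1})\lra\Hom(\cL/p,\bar T).
\]
There is no ramification at the cusps, because the classes $\xi_\lambda$ are parabolic. Since $p>k+3$, the $\SL_2(\F_p)$-module $\Sym^k\F_p^2$ is irreducible and has trivial first cohomology. By inflation--restriction, $\xi$ is geometrically non-trivial. By irreducibility, so is $\xi(\cdot)l$ for each non-zero $l\in\cL/p$.

Choose a prime $q$ whose Frobenius on $F_1$ is complex conjugation, large enough for these covers to have good reduction. There are infinitely many such primes, so we may assume that the prime-to-$q$ part of $D_{x_i}$ tends to infinity. The fields $F_1$ and $F_{x_i}$ have residue field $\F_{q^2}$ at $q$. For $F_{x_i}$, this is because the uniformiser $q$ of $K_q$ acts through a diamond operator and $q\equiv-1\pmod N$. As $q\equiv-1\pmod{Np}$, all supersingular points of $\mathcal X$ are rational over $\F_{q^2}$.

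Give each $x_i$ a full level structure. We may assume that $Q_{x_i}^r$ then corresponds to a fixed $l\neq0$. For $\sigma\in G_F$, the value of $\kappa_1(\sigma x_i)$ on a Frobenius element at $q$ is $\xi(\mathrm{Frob}_s)l$, where $s$ is the reduction of $\sigma x_i$ with its level structure. Now apply Lemma \ref{lem:equi} to the algebra $B$ ramified at $q$ and $\infty$, and to the map from $X$ to the supersingular points of level $Np$. The image of a $\hat B^1$-orbit is the set of supersingular points of one component $\mathcal X$. We conclude that $\xi(\mathrm{Frob}_s)l$ takes one value $w\in\bar T$ at all supersingular points $s$ of $\mathcal X$.

The homomorphism $\xi(\cdot)l-\deg(\cdot)w$ on $\pi_1(\mathcal X_{\F_{q^2}})$ defines an \'etale cover in which all supersingular points split completely. By Ihara's theorem \cite{Iha}, every such cover is trivial. Hence $\xi(\cdot)l$ is geometrically trivial, a contradiction.
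\end{proof}

\end{document}
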